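\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Sp{\mathbb{S}^{n-1}}
\newcommand\les{\lesssim}
\newcommand\lea{\lessapprox}
\newcommand\one{\mathbf{1}}
\newcommand{\calB}{\mathcal B}
\newcommand{\calK}{\mathcal K}
\newcommand{\calQ}{\mathcal Q}
\newcommand{\calX}{\mathcal X}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theo}{Theorem}
\numberwithin{theo}{section}
\newtheorem{lema}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{corol}[theo]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title[Calder\'on's problem in $W^{1,n}$ and below]{Calder\'on's problem in $W^{1,n}$ and below: $\epsilon$-removal and localization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in dimensions $n\ge3$ the Dirichlet-to-Neumann map determines a conductivity in $H^1\cap W^{s,n/s}$, provided $s<1$ is close enough to $1$. This contains Brown's conjecture on conductivities in $W^{1,n}$. We deduce it from a second result, a bilinear estimate without $\epsilon$-loss for functions localized in frequency near a sphere of codimension two. For $n\geq4$ we use the Kakeya maximal estimate, a consequence of the recent solution of the local smoothing conjecture.
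\end{abstract}

\maketitle

\section{Introduction}

For $n\ge3$, let $\Omega\subset\R^n$ be a bounded Lipschitz domain. By a conductivity we mean a measurable function $\gamma:\Omega\to(0,\infty)$ such that $\gamma$ and $\gamma^{-1}$ are bounded. For $h\in H^{1/2}(\partial\Omega)$, let $U_h\in H^1(\Omega)$ be the solution of
\[
\dv(\gamma\nabla U)=0\ \text{ in }\Omega,\qquad U|_{\partial\Omega}=h.
\]
The Dirichlet-to-Neumann map $\Lambda_\gamma:H^{1/2}(\partial\Omega)\to H^{-1/2}(\partial\Omega)$ is given by
\[
\langle\Lambda_\gamma h,h'\rangle=\int_\Omega\gamma\,\nabla U_h\cdot\nabla U_{h'}\,dx .
\]
Calder\'on \cite{Ca} asked whether
\begin{equation}\label{uniq}
\Lambda_{\gamma_1}=\Lambda_{\gamma_2}\quad\Longrightarrow\quad\gamma_1=\gamma_2 .
\end{equation}

In the plane no regularity is needed, by the theorem of Astala and P\"aiv\"arinta \cite{AP}. For $n\ge3$ two conjectures have guided the subject. The first, due to Uhlmann, is that \eqref{uniq} holds for Lipschitz conductivities. The second, usually attributed to Brown (see \cite{BT,Ha}), is that it holds in the scale invariant class $W^{1,n}(\Omega)$. We are concerned with the second one.

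Sylvester and Uhlmann \cite{SU} proved \eqref{uniq} for smooth conductivities by constructing exponentially growing solutions. The regularity was lowered to $\frac32$ derivatives in \cite{Br1,PPU,BT}. Haberman and Tataru \cite{HT} introduced spaces adapted to the conjugated Laplacian and averaged over the exponential weight; this covered $C^1$ conductivities and Lipschitz ones close to a constant. Caro and Rogers \cite{CR} then proved the Lipschitz conjecture.

Haberman \cite{Ha} proved Brown's conjecture for $n=3,4$. For $n\ge5$ his argument needs more than one derivative. The excess was reduced by Ham, Kwon and Lee \cite{HKL} and by Ponce-Vanegas \cite{PV}, who used bilinear restriction estimates. The class in \cite{PV} is $W^{t,p}$ with $n\le p<\infty$ and $t>1+\frac{n-5}{2p}$, with an extra hypothesis at the boundary in high dimensions. To our knowledge, for $n\ge5$ uniqueness in $W^{1,p}$ has not been established for any finite $p$.

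We will use the Kakeya maximal estimate. For $0<\delta\le1$ and $\theta\in\Sp$, let $f^*_\delta(\theta)$ be the supremum of the averages of $|f|$ over the tubes of length $1$ and radius $\delta$ parallel to $\theta$. The estimate states that for every $\epsilon>0$
\begin{equation}\label{kak}
\|f_\delta^*\|_{L^n(\Sp)}\le C_\epsilon\,\delta^{-\epsilon}\|f\|_{L^n(\R^n)} .
\end{equation}
It follows from the local smoothing conjecture for the wave equation, by way of the Bochner--Riesz and restriction conjectures \cite{So,Ta,Bo}. The local smoothing conjecture has been proved in all dimensions in recent preprints of OpenAI \cite{OA}; see also the account by Wang \cite{Wa}. For $n\ge4$ our theorems depend on that work, and they do so only through \eqref{kak}. For $n=3$ we do not use \eqref{kak}.

Set
\[
s_3=\frac67,\qquad s_n=1-\frac1{8n(n+1)(2n+1)}\quad\text{for }n\ge4 .
\]
Our first result is the following.

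\begin{theo}\label{main}
Let $n\ge3$ and $s_n<s<1$. Let $\gamma_1,\gamma_2\in H^1(\Omega)\cap W^{s,n/s}(\Omega)$ be conductivities. If $\Lambda_{\gamma_1}=\Lambda_{\gamma_2}$, then $\gamma_1=\gamma_2$.
\end{theo}

The space $W^{s,n/s}$ has the same scaling as $W^{1,n}$ and is larger. We assume neither smallness nor continuity, and we have not tried to optimize $s_n$. Two special cases are worth recording.

\begin{corol}\label{cor}
Let $n\ge3$.

i) Uniqueness \eqref{uniq} holds for conductivities in $W^{1,n}(\Omega)$.

ii) Uniqueness \eqref{uniq} holds for conductivities in $H^1(\Omega)\cap C^\alpha(\overline\Omega)$, if $s_n<\alpha<1$.
\end{corol}

Part i) is Brown's conjecture. Part ii) allows conductivities whose gradient lies in no $L^r$ with $r>2$, so it goes beyond \cite{Ha} in dimensions $3$ and $4$ as well.

Our second result is the estimate behind Theorem \ref{main}. For $\theta\in\Sp$, the operator $-e^{-x\cdot\theta}\Delta e^{x\cdot\theta}$ has symbol
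\[
P_\theta(\xi)=|\xi|^2-1-2i\,\theta\cdot\xi ,
\]
which vanishes on the sphere $\Sigma_\theta=\Sp\cap\theta^\perp$ of codimension two. As in \cite{HT}, we use the norm
\[
\|u\|_\theta^2=(2\pi)^{-n}\int|P_\theta(\xi)|\,|\hat u(\xi)|^2\,d\xi .
\]
Fix $C_0\ge2$ and define
\[
N_\theta(V)=\sup\Big|\int V\,u\,\bar v\,dx\Big| ,
\]
where the supremum is over $u,v\in L^2(\R^n)$ with Fourier support in $\{|\xi|\le C_0\}$ and $\|u\|_\theta,\|v\|_\theta\le1$. If $V=\partial_jf$, the derivative is understood to fall on $u\bar v$.

\begin{theo}\label{bil}
Let $n\ge3$, $s_n<s<1$ and $p=n/s$. There is $C=C(n,s,C_0)$ such that, for $j=1,\dots,n$,
\begin{equation}\label{bile}
\int_{\Sp}N_\theta(\partial_jf)\,d\theta\le C\|f\|_{L^p},\qquad
\int_{\Sp}N_\theta(f)\,d\theta\le C\|f\|_{L^{p/2}} .
\end{equation}
\end{theo}

The main point is that $p>n$ in the first inequality. If one takes absolute values and applies \eqref{kak}, one obtains it only for $p<n$. Averaging this operator norm over $\theta$ is an idea of Haberman \cite{Ha}, as is the observation that only the frequencies of $f$ near $\theta^\perp$ matter. The transversality of $u$ and $v$ was exploited in \cite{HKL,PV}, and Kakeya-type averages appear in \cite{PV}.

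Section \ref{prel} fixes the notation, collects the results we quote and extends the conductivities to $\R^n$. Theorem \ref{bil} is proved in Section \ref{eps}, and Theorem \ref{main} in Section \ref{pde}.

The proof of Theorem \ref{bil} adapts the two mechanisms in Bejenaru's work \cite{Be} on the multilinear restriction estimate. The first is $\epsilon$-removal, which goes back to Tao \cite{Ta}. One works with a set of given size and invokes the near-optimal estimate only at scales polynomial in that size, so that the loss becomes a small change of exponent. The second is the gain from localization. A function whose Fourier transform lies in a thin neighborhood of a submanifold is spread out in the normal directions, and so it has little mass in a slab transversal to one of them. In \cite{Be} this is combined with a Loomis--Whitney inequality; here it is combined with \eqref{kak}.

We use both normal directions of $\Sigma_\theta$. The direction $\theta$ replaces $f$ by its averages along lines parallel to $\theta$. We split $f$ into small frequency boxes and apply \eqref{kak} to each piece. This shows that, for most $\theta$, the lines along which an oscillating $f$ has a large average are confined to a few thin slabs. The other normal direction is transversal to these slabs, and the resulting power gain takes us past $p=n$.

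In the proof of Theorem \ref{main} the gradient of $\gamma$ is too rough for the usual reduction to a Schr\"odinger equation. We conjugate by a regularized conductivity, in the spirit of \cite{PPU}. We then treat the low frequencies by Theorem \ref{bil} and the high frequencies by ellipticity.

\section{Notation, known estimates and reductions}\label{prel}

We write $A\les B$ if $A\le CB$, where $C$ may depend on $n,s,C_0$ and, in Section \ref{pde}, on the conductivities. We use $\hat f(\xi)=\int e^{-ix\cdot\xi}f(x)\,dx$ and call the support of $\hat f$ the spectrum of $f$. Unit cubes are those of the lattice $\Z^n$. We put
\[
w_K(x)=K^{-n}\Big(1+\frac{|x|}K\Big)^{-n-1},\qquad
\Phi_{\theta,R}w(x)=\int_\R w(x-t\theta)\Big(1+\frac{|t|}R\Big)^{-3}\frac{dt}R .
\]
If $h$ has spectrum in $\{|\xi|\les1\}$ and $1\le r<\infty$, then for every unit cube $q$ and every $x\in q$
\begin{equation}\label{locc}
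\sup_q|h|^r\les|h|^r*w_1(x),\qquad\text{and hence}\qquad\sum_q\sup_q|h|^r\les\|h\|_{L^r}^r .
\end{equation}

The next lemma contains the gain from localization. Part ii) is the form we need of the estimate on which \cite[Section 4]{Be} rests.

\begin{lema}\label{loc}
Let $u\in L^2(\R^n)$ and $\theta\in\Sp$.

i) If the spectrum of $u$ lies in $\{|\xi\cdot\theta|\le R^{-1}\}$, then for every $w\ge0$
\[
\int w|u|^2\les\|\Phi_{\theta,R}w\|_{L^\infty}\|u\|_{L^2}^2 .
\]

ii) Suppose that every line parallel to $\theta$ meets the spectrum of $u$ in a set of length at most $\mu$. Then for every interval $I$
\[
\int_{\{x\cdot\theta\in I\}}|u|^2\les\mu|I|\,\|u\|_{L^2}^2 .
\]
\end{lema}

\begin{proof}
In i), $u$ is reproduced by convolution along $\theta$ with a Schwartz function at scale $R$. Hence $|u|^2\les\Phi_{\theta,R}|u|^2$, and the claim follows because $\Phi_{\theta,R}$ is symmetric. In ii), take $\theta$ to be the last coordinate vector. By Plancherel in the other variables and Cauchy--Schwarz in $\xi_n$,
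\[
\sup_{x_n}\int|u(x',x_n)|^2dx'\les\int\Big(\int|\hat u(\xi',\xi_n)|\,d\xi_n\Big)^2d\xi'\les\mu\|u\|_{L^2}^2 .\qedhere
\]
\end{proof}

For a union $Z$ of unit cubes and $R\ge1$, let
\[
\calK_R(Z;\theta)=\sup_{x\in\R^n}\big|\{t\in[0,R]:x+t\theta\in Z\}\big| .
\]
Then $\Phi_{\theta,R}\one_Z\les R^{-1}\calK_R(Z;\theta)$. Apply \eqref{kak} with $\delta=R^{-1}$ to the indicator function of the unit neighborhood of $Z$, rescaled by $R^{-1}$. This gives
\begin{equation}\label{kakZ}
\int_{\Sp}\calK_R(Z;\theta)^n\,d\theta\le C_\epsilon R^\epsilon|Z| .
\end{equation}

Next we quote a theorem of Carbery, Iliopoulou and Wang \cite{CIW}, which they derive from refined decoupling. For $g\in L^2(\Sp)$, $w\ge0$ and any ball $B_R$ of radius $R\ge1$,
\begin{equation}\label{ciw}
\int_{B_R}|\widehat{g\,d\sigma}|^2\,w\le C_\epsilon R^\epsilon\sup_T\Big(\int_Tw^{\frac{n+1}2}\Big)^{\frac2{n+1}}\|g\|_{L^2}^2 ,
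\end{equation}
where $T$ ranges over the tubes of length $R$ and radius $R^{1/2}$. We use it in the following form.

\begin{lema}\label{flat}
Let $K\ge2$, and let $v\in L^2$ have spectrum in $\{||\xi|-1|\le K^{-2}\}$. Then for every $w\ge0$
\[
\int w|v|^2\le C_\epsilon K^\epsilon\sup_Q\Big(\frac1{|Q|}\int_Qw^{\frac{n+1}2}\Big)^{\frac2{n+1}}\|v\|_{L^2}^2 ,
\]
where $Q$ ranges over the cubes of the lattice $K\Z^n$.
\end{lema}

\begin{proof}
Cover $\R^n$ by boundedly overlapping balls $B$ of radius $K^2$. Choose bumps $\phi_B$ with spectrum in $\{|\xi|\le K^{-2}\}$, such that $|\phi_B|\ge1$ on $B$ and $\sum_B|\phi_B|^2\les1$. In polar coordinates, $\phi_Bv$ is an integral of extensions from spheres of radius $r$, with $|r-1|\le2K^{-2}$. Cauchy--Schwarz in $r$ and \eqref{ciw} give
\[
\int_Bw|v|^2\le C_\epsilon K^{\epsilon-2}\sup_T\Big(\int_Tw^{\frac{n+1}2}\Big)^{\frac2{n+1}}\|\phi_Bv\|_{L^2}^2 .
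\]
Each $T$ is covered by $O(K)$ cubes $Q$, of total volume $O(K^{n+1})$. It remains to sum over $B$.
\end{proof}

Finally we extend the conductivities of Theorem \ref{main}. Let $p=n/s$. Brown \cite{Br2} proved that on a Lipschitz domain $\Lambda_\gamma$ determines the boundary trace of a conductivity $\gamma\in W^{1,1}(\Omega)$; see also \cite{Ha}. Thus $\log\gamma_2-\log\gamma_1$ has trace zero. Since $\frac1p<s<1$, its extension by zero belongs to $H^1(\R^n)\cap W^{s,p}(\R^n)$, see \cite[Chapter 1]{Gr}.

Stein's extension operator \cite[Chapter VI]{St} is bounded on $L^\infty$, on $H^1$ and, by interpolation, on $W^{s,p}$. Let $a_1$ be the extension of $\log\gamma_1$, multiplied by a cutoff equal to $1$ on $\overline\Omega$. Let $a_2=a_1+\one_\Omega(\log\gamma_2-\log\gamma_1)$. We may therefore assume that
\begin{equation}\label{ext}
\gamma_j=e^{a_j},\qquad a_j\in L^\infty\cap H^1\cap W^{s,p}(\R^n)\text{ has compact support},\qquad a_1=a_2\text{ outside }\Omega .
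\end{equation}

\section{The $\epsilon$-removal argument}\label{eps}

In this section we prove Theorem \ref{bil}. We write $A\lea B$ if $A\le C_\epsilon L^\epsilon B$ for every $\epsilon>0$, where $L$ is the parameter in the following proposition.

\begin{prop}\label{sets}
Let $L\ge1$ be such that $L^n$ is a power of $2$. Let $E$ be a union of at most $L^n$ unit cubes and let $|f|\le\one_E$. Then
\begin{equation}\label{setse}
\int_{\Sp}N_\theta(\partial_jf)\,d\theta\lea L^{s_n},\qquad\int_{\Sp}N_\theta(f)\,d\theta\lea L^{3/2} .
\end{equation}
\end{prop}

The loss here does not depend on the diameter of $E$, and this is what allows us to remove it.

\begin{proof}[Proof of Theorem \ref{bil}]
The function $u\bar v$ has spectrum in $\{|\xi|\le2C_0\}$. After convolving $f$ with a fixed Schwartz function, we may assume that its spectrum lies in $\{|\xi|\le3C_0\}$. Order the unit cubes so that $\sup_q|f|$ is non-increasing. For $k\geq 0$, let $f_k$ be the restriction of $f$ to the cubes whose rank is in $[2^k,2^{k+1})$, and let $L=2^{k/n}$. By \eqref{locc},
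\[
\|f_k\|_{L^\infty}\les L^{-s}\|f\|_{L^p},\qquad\|f_k\|_{L^\infty}\les L^{-2s}\|f\|_{L^{p/2}} .
\]
We apply \eqref{setse} to each $f_k$. The sums over $k$ converge because $s>s_n$ and $2s>\frac32$.
\end{proof}

We turn to Proposition \ref{sets}. Let $u,v$ be as in the definition of $N_\theta$ and put $d(\xi)=\dist(\xi,\Sigma_\theta)$. For $|\xi|\le C_0$ the quantities $|P_\theta(\xi)|$ and $d(\xi)$ are comparable. For dyadic $\mu\les1$, define $u_\mu$ by restricting $\hat u$ to $\{\mu/2<d\le\mu\}$, and define $v_\nu$ in the same way. Then
\begin{equation}\label{mod}
\|u_\mu\|_{L^2}^2\les\mu^{-1}\|u_\mu\|_\theta^2,\qquad\sum_\mu\|u_\mu\|_\theta^2\le1 .
\end{equation}
We treat $n\ge4$ first and return to $n=3$ at the end of the section.

We begin with the estimate that ignores oscillation. Put $\calK(\theta)=L+\calK_{L^n}(E;\theta)$. By \eqref{kakZ},
\begin{equation}\label{Kav}
\int_{\Sp}\calK(\theta)\,d\theta\lea L .
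\end{equation}
Call a weight $w$ \emph{admissible} if $0\le w\le\rho*\one_E$ for a positive measure $\rho$ of mass $O(1)$. Such a weight satisfies $w\les1$. Since $\Phi_{\theta,R}$ commutes with translations, it also satisfies
\begin{equation}\label{adm}
\Phi_{\theta,R}w\les R^{-1}\calK(\theta),\qquad0<R\le L^n .
\end{equation}

Let $u_*=\sum_{\mu\le L^{-n}}u_\mu$. Because $\Sigma_\theta$ has codimension two, Cauchy--Schwarz gives
\[
\|u_*\|_{L^\infty}^2\les\int_{\{d\le L^{-n}\}}\frac{d\xi}{d(\xi)}\les L^{-n} .
\]
This disposes of all spatial scales larger than $L^n$. There are $O(\log(2L))$ other values of $\mu$, and for these we use Lemma \ref{loc} i) with $R=\mu^{-1}$, together with \eqref{mod} and \eqref{adm}. For admissible $w$ we obtain
\begin{equation}\label{crude}
\int w|u_*|^2\les1,\qquad\int w|u_\mu|^2\les\calK(\theta)\quad(\mu>L^{-n}),\qquad\int w|u|^2\lea\calK(\theta).
\end{equation}
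The same bounds hold for $v$. Hence $N_\theta(f)\lea\calK(\theta)$, which proves the second estimate in \eqref{setse}, with $L$ in place of $L^{3/2}$.

We now prove the first estimate. By translation invariance, $N_\theta(\rho*f)\le\|\rho\|_{L^1}N_\theta(f)$. In particular $N_\theta(\partial_jf)\les N_\theta(f)$, so we may assume that $L$ is large. Put
\[
\kappa=1-s_n,\qquad\lambda=L^{-\kappa} .
\]
Take $\phi_0\in C_c^\infty(\R^n)$ equal to $1$ for $|\xi|\le2$. On $\{|\xi|\le2C_0\}$ write
\[
1=\phi_0(\xi/\lambda)+\sum_B\phi_B(\xi).
\]
Here the $\phi_B$ are smooth bumps adapted to $O(\lambda^{-2n})$ balls $B$ of radius $\lambda^2/100$, with centers in $\{\lambda\le|\xi|\le3C_0\}$. The kernel of $\partial_j\phi_0(D/\lambda)$ has $L^1$ norm $O(\lambda)$, so this term contributes $\lea\lambda L=L^{s_n}$ to \eqref{setse}. Since $(2n+1)\kappa=\frac1{8n(n+1)}$, it suffices to show that each $g=\partial_j\phi_B(D)f$ satisfies
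\begin{equation}\label{goal}
\int_{\Sp}N_\theta(g)\,d\theta\lea L^{1-\frac1{8n(n+1)}} .
\end{equation}
Note that $|g|$ and $|g|^2$ are admissible and that $\|g\|_{L^2}^2\les L^n$.

We expand $\int gu\bar v$. By Cauchy--Schwarz and \eqref{crude}, the terms containing $u_*$ or $v_*$ are $\lea\calK(\theta)^{1/2}$. There remain $O(\log^2L)$ terms $\int gu_\mu\bar v_\nu$ with $\mu,\nu>L^{-n}$. Complex conjugation exchanges $u$ and $v$ and replaces $g$ by a function of the same kind, so we may assume that $\mu\le\nu$. If $\nu>L^{-1/2}$, then \eqref{crude} and \eqref{mod} give
\[
\Big|\int gu_\mu\bar v_\nu\Big|\les\calK(\theta)^{1/2}\|v_\nu\|_{L^2}\les\calK(\theta)^{1/2}L^{1/4}.
\]
By \eqref{Kav}, the terms considered so far contribute $\lea L^{3/4}$ to \eqref{goal}.

We are left with the case $R:=\nu^{-1}\in[L^{1/2},L^n]$, in which we can localize both $g$ and $v_\nu$ further. Fix $\chi\in C_c^\infty(-3,3)$ equal to $1$ on $[-2,2]$. The spectrum of $u_\mu\bar v_\nu$ lies in $\{|\xi\cdot\theta|\le2/R\}$, so we may replace $g$ by
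\[
G_\theta=\chi(R\,\theta\cdot D)g .
\]
Since $|G_\theta|\les\Phi_{\theta,R}|g|$, the weight $|G_\theta|$ is admissible, and by \eqref{adm}
\begin{equation}\label{Gsup}
|G_\theta|\les R^{-1}\calK(\theta).
\end{equation}

Next, a frequency $\xi$ of $v_\nu$ contributes only if $\xi-\omega$ is a frequency of $u_\mu$ for some $\omega\in B$. Both $\xi$ and $\xi-\omega$ are then within $R^{-1}$ of $\Sp$, so $2\xi\cdot\omega=|\omega|^2+O(R^{-1})$. As $|\omega|\ge0.99\lambda$ and $R^{-1}\ll\lambda^2$, the point $\xi$ belongs to
\[
\Xi=\big\{\xi:\ ||\xi|-1|\le R^{-1},\ \ \xi\cdot\omega\ge\lambda^2/4\ \text{ for all }\omega\in2B\big\},
\]
where $2B$ is the concentric ball of twice the radius. We may therefore restrict $\hat v_\nu$ to $\Xi$; call the resulting function $v'$. The power gain comes from the following lemma.

\begin{lema}\label{gain}
Let $g$ and $R$ be as above. There is a function $\Gamma\ge0$ on $\Sp$ with $\int\Gamma\,d\theta\lea L^{1-\frac1{4n(n+1)}}$ such that
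\[
\int|G_\theta|\,|h|^2\lea\Gamma(\theta)\,R^{-1}\|h\|_{L^2}^2
\]
for all $\theta\in\Sp$ and all $h\in L^2$ with spectrum in $\Xi$.
\end{lema}

Assume the lemma for the moment. By \eqref{mod} we have $R^{-1}\|v'\|_{L^2}^2\les1$, so
\[
\Big|\int gu_\mu\bar v_\nu\Big|\le\Big(\int|G_\theta||u_\mu|^2\Big)^{\frac12}\Big(\int|G_\theta||v'|^2\Big)^{\frac12}\lea\calK(\theta)^{\frac12}\Gamma(\theta)^{\frac12} .
\]
The right side does not depend on $u$ or $v$. Summing over $\mu,\nu$, integrating in $\theta$ and using \eqref{Kav}, we obtain \eqref{goal}.

\begin{proof}[Proof of Lemma \ref{gain}]
Put
\[
K=L^{1/4},\qquad\beta=K^{-\frac1{2n}},\qquad\varrho=\beta^2L/R .
\]
Then $K^2\le R$ and $K^{-1}\ll\lambda^2$.

We first split $g$ in frequency. Take $\psi\in C_c^\infty(\R^n)$ whose integer translates sum to $1$. For $\omega\in K^{-1}\Z^n$, let
\[
g_\omega=\psi(K(D-\omega))g,\qquad G_{\theta,\omega}=\chi(R\,\theta\cdot D)g_\omega .
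\]
Then $g_\omega=0$ unless $\omega\in2B$, and $G_{\theta,\omega}=0$ unless in addition
\begin{equation}\label{perp}
|\omega\cdot\theta|\les K^{-1} .
\end{equation}
We have $g_\omega(x)=\int g(x-y)K^{-n}\check\psi(y/K)e^{i\omega\cdot y}dy$. Periodizing and using Parseval's identity on the torus of side $2\pi K$, we get
\begin{equation}\label{bessel}
\sum_\omega|g_\omega|^2\les|g|^2*w_K .
\end{equation}

For dyadic $\alpha$ with $L^{-2n}\le\alpha\les1$, let $Z_{\omega,\alpha}$ be the union of the unit cubes $q$ with $\alpha/2<\sup_q|g_\omega|\le\alpha$. These sets do not depend on $\theta$. By \eqref{locc} and \eqref{bessel},
\begin{equation}\label{levels}
\sum_{\omega,\alpha}\alpha^2\one_{Z_{\omega,\alpha}}\les|g|^2*w_K*w_1,\qquad\sum_{\omega,\alpha}\alpha^2|Z_{\omega,\alpha}|\les L^n .
\end{equation}
Put $m_{\omega,\alpha}=\Phi_{\theta,R}\one_{Z_{\omega,\alpha}}$. The first sum in \eqref{levels} is an admissible weight, so $\sum_{\omega,\alpha}\alpha^2m_{\omega,\alpha}\les\calK(\theta)/R$ by \eqref{adm}. Moreover
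\[
|G_{\theta,\omega}|\les L^{-2n}+\sum_\alpha\alpha\,m_{\omega,\alpha},\qquad m_{\omega,\alpha}^2\le\varrho\,m_{\omega,\alpha}+\varrho^{2-n}m_{\omega,\alpha}^n .
\]
There are $O(\log L)$ values of $\alpha$ and $O(K^n)$ values of $\omega$, and $K^nL^{-4n}\le\varrho\calK(\theta)/R$. Therefore
\begin{equation}\label{split}
\sum_\omega|G_{\theta,\omega}|^2\lea\frac{\varrho\,\calK(\theta)}R+\varrho^{2-n}\sideset{}{'}\sum_{\omega,\alpha}\alpha^2m_{\omega,\alpha}^n ,
\end{equation}
where the prime restricts the sum to those $\omega\in2B$ that satisfy \eqref{perp}.

We now introduce the slabs. For $\omega\in2B$, cut $\R^n$ into consecutive slabs $S_{\omega,l}$, $l\in\Z$, orthogonal to $\omega$ and of thickness $R/(\lambda K)\ge1$. Let $Z_{\omega,\alpha,l}$ be the union of the cubes of $Z_{\omega,\alpha}$ whose centers lie in $S_{\omega,l}$. Define
\[
T(\theta)=\sum_{\omega,\alpha,l}\alpha^2\,\calK_R(Z_{\omega,\alpha,l};\theta)^n .
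\]
We apply \eqref{kakZ} to each set $Z_{\omega,\alpha,l}$ separately. By \eqref{levels},
\begin{equation}\label{Tav}
\int_{\Sp}T(\theta)\,d\theta\lea L^n .
\end{equation}

Suppose that $\omega\in 2B$ satisfies \eqref{perp}. Since $|\omega|\gtrsim\lambda$, a segment of length $R$ parallel to $\theta$ meets $O(1)$ of the slabs $S_{\omega,l}$. So if $x\in S_{\omega,l}$ and $x-t\theta\in Z_{\omega,\alpha,l'}$, then $1+|t|/R\gtrsim1+|l-l'|$. It follows that
\[
\sup_{S_{\omega,l}}m_{\omega,\alpha}\les R^{-1}\sum_{l'}(1+|l-l'|)^{-2}\,\calK_R(Z_{\omega,\alpha,l'};\theta).
\]
By Young's inequality in $l$,
\begin{equation}\label{few}
\sideset{}{'}\sum_{\omega,\alpha}\alpha^2\sum_l\sup_{S_{\omega,l}}m_{\omega,\alpha}^n\les R^{-n}T(\theta).
\end{equation}

On the half-space $\{\xi\cdot\omega\ge\lambda^2/4\}$, the derivative of $|\xi|^2$ in the direction $\omega/|\omega|$ is $\gtrsim\lambda^2$. Hence every line parallel to $\omega$ meets $\Xi$ in a set of length $\les\lambda^{-2}R^{-1}$. By Lemma \ref{loc} ii),
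\begin{equation}\label{slab}
\int_{S_{\omega,l}}|h|^2\les\lambda^{-3}K^{-1}\|h\|_{L^2}^2 .
\end{equation}
Combining \eqref{split}, \eqref{few} and \eqref{slab}, we obtain
\begin{equation}\label{sq}
\int\sum_\omega|G_{\theta,\omega}|^2\,|h|^2\lea\Big(\frac{\varrho\,\calK(\theta)}R+\frac{\varrho^{2-n}\,T(\theta)}{\lambda^3KR^n}\Big)\|h\|_{L^2}^2 .
\end{equation}

It remains to pass from this square function to $G_\theta$. On each cube $Q$ of the lattice $K\Z^n$, let $H$ be equal to $|Q|^{-1}\int_Q|G_\theta|^2$. If we multiply the $G_{\theta,\omega}$ by a bump adapted to $Q$ with spectrum in $\{|\xi|\le K^{-1}\}$, their spectra still have bounded overlap. Hence
\[
H\les\sum_\omega|G_{\theta,\omega}|^2*w_K .
\]
Since \eqref{sq} holds for every translate of $h$, the integral $\int H|h|^2$ is also bounded by the right side of \eqref{sq}.

Let $Y$ be the union of the cubes $Q$ on which $H>\beta(\calK(\theta)/R)^2$. On any other cube, \eqref{Gsup} and $\frac{n+1}2\ge2$ give
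\[
\frac1{|Q|}\int_Q|G_\theta|^{\frac{n+1}2}\les\beta\Big(\frac{\calK(\theta)}R\Big)^{\frac{n+1}2} .
\]
As $R^{-1}\le K^{-2}$, Lemma \ref{flat} applies and yields
\[
\int_{\R^n\setminus Y}|G_\theta||h|^2\lea\beta^{\frac2{n+1}}\calK(\theta)\,R^{-1}\|h\|_{L^2}^2 .
\]
On $Y$ we have $|G_\theta|\les\beta^{-1}R\,\calK(\theta)^{-1}H$, by \eqref{Gsup}. We use the bound for $\int H|h|^2$, together with $\calK(\theta)\ge L$, $K^{-1}=\beta^{2n}$ and $\varrho=\beta^2L/R$, to get
\[
\int_Y|G_\theta||h|^2\lea\big(\beta L+\beta^3\lambda^{-3}L^{1-n}T(\theta)\big)R^{-1}\|h\|_{L^2}^2 .
\]
Since $\beta=L^{-1/(8n)}$, we have $\beta^3\lambda^{-3}\le\beta\le\beta^{2/(n+1)}=L^{-\frac1{4n(n+1)}}$. So we may take
\[
\Gamma(\theta)=L^{-\frac1{4n(n+1)}}\big(\calK(\theta)+L^{1-n}T(\theta)\big).
\]
The bound for $\int\Gamma\,d\theta$ follows from \eqref{Kav} and \eqref{Tav}.
\end{proof}

We finish with Proposition \ref{sets} for $n=3$, where an $L^2$ argument suffices. For $\mu\le\nu$, let
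\[
M_\theta(k)=\big|\{\xi:\ d(\xi)\le\mu,\ d(\xi+k)\le\nu\}\big| .
\]
Cauchy--Schwarz on the Fourier side gives
\begin{equation}\label{HS}
\Big|\int Vu_\mu\bar v_\nu\Big|^2\les\|u_\mu\|_{L^2}^2\|v_\nu\|_{L^2}^2\int|\hat V(k)|^2M_\theta(k)\,dk .
\end{equation}
Since $M_\theta\les\mu^2$, we get $|\int fu_\mu\bar v_\nu|\les(\mu/\nu)^{1/2}\|f\|_{L^2}\|u_\mu\|_\theta\|v_\nu\|_\theta$. By Schur's test, $N_\theta(f)\les\|f\|_{L^2}\le L^{3/2}$.

For the derivative, note that $M_\theta(k)=0$ unless $|k|\les1$ and $|k\cdot\theta|\le2\nu$. For fixed $k$, the latter condition holds on a set of $\theta$ of measure $\les\nu/|k|$. If $\xi$ is counted in $M_\theta(k)$, then a nearest point $\xi_0$ on the circle $\Sigma_\theta$ satisfies $2\xi_0\cdot k=-|k|^2+O(\nu)$. When $|k|\ge4\nu$, the projection of $k$ to $\theta^\perp$ has length comparable to $|k|$, so these points $\xi_0$ form a set of length $\les(\nu/|k|)^{1/2}$. When $|k|<4\nu$ the same bound is trivial. Thus $M_\theta(k)\les\mu^2(\nu/|k|)^{1/2}$, and
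\[
|k|^2\int_{\mathbb S^2}M_\theta(k)\,d\theta\les\mu^2\nu^{3/2} .
\]
Let $c_{\mu,\nu}(\theta)$ be the supremum of $|\int\partial_jf\,u_\mu\bar v_\nu|$ over $u$ and $v$. By \eqref{HS} and \eqref{mod},
\[
\|c_{\mu,\nu}\|_{L^2(\mathbb S^2)}\les\mu^{1/2}\nu^{1/4}\|f\|_{L^2}\le(\mu\nu)^{3/8}L^{3/2} .
\]
Since $|f|\le1$, we also have $c_{\mu,\nu}\les(\mu\nu)^{-1/2}$. The case $\mu>\nu$ is symmetric. Hence
\[
\int_{\mathbb S^2}N_\theta(\partial_jf)\,d\theta\les\sum_{\mu,\nu}\min\big((\mu\nu)^{3/8}L^{3/2},(\mu\nu)^{-1/2}\big)\lea L^{6/7}.
\]
This completes the proof of Proposition \ref{sets}.

\section{Proof of Theorem \ref{main}}\label{pde}

Let $a$ be one of the functions $a_1,a_2$ in \eqref{ext}, and let $\gamma=e^a$ and $M=\|a\|_{L^\infty}$. Fix an even function $\varphi\ge0$ in $C_c^\infty(\{|x|<1\})$ with integral $1$. For $\tau\ge1$ put
\[
a^\tau=\tau^n\varphi(\tau\,\cdot)*a,\qquad\sigma=e^{a^\tau/2},\qquad b=a-a^\tau,\qquad A=\tfrac12\nabla a^\tau .
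\]
For $W,W'\in H^1_{loc}$, one of which has compact support, we have
\[
\calB(W,W'):=\int\gamma\,\nabla(\sigma^{-1}W)\cdot\nabla(\sigma^{-1}W')=\int\nabla W\cdot\nabla W'+\calQ(W,W'),
\]
where
\begin{equation}\label{Q}
\calQ(W,W')=\int(e^b-1)\nabla W\cdot\nabla W'-e^bA\cdot\nabla(WW')+e^b|A|^2WW' .
\end{equation}
The coefficients of $\calQ$ are bounded and are supported in a ball independent of $\tau$. So $\calQ$ is defined on all of $H^1_{loc}\times H^1_{loc}$.

Let $P(\xi)=\tau^2P_\theta(\xi/\tau)$. Let $\calX$ be the Hilbert space of inverse Fourier transforms of functions in $L^2(|P|\,d\xi)$, with $\|u\|_\calX^2=(2\pi)^{-n}\int|P||\hat u|^2$. Since $1/|P|$ is locally integrable, each $u\in\calX$ is the sum of a function in $H^1$ and a function whose Fourier transform is integrable and compactly supported. Thus $\calX$ embeds continuously in $H^1_{loc}$. Its norm is unchanged by complex conjugation and by $\theta\mapsto-\theta$.

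We need two lemmas. The first one solves the conjugated equation.

\begin{lema}\label{solve}
There are functions $\delta_\tau\ge0$ on $\Sp$, with $\int\delta_\tau\,d\theta\to0$ as $\tau\to\infty$, such that the following holds whenever $\delta_\tau(\theta)\le1$. For $u,v\in\calX$,
\begin{equation}\label{Qb}
|\calQ(e^{\tau x\cdot\theta}u,e^{-\tau x\cdot\theta}v)|\les\|u\|_\calX\|v\|_\calX .
\end{equation}
Moreover, for every bounded linear functional $\ell$ on $\calX$ there is $u\in\calX$ with $\|u\|_\calX\les\|\ell\|$ and
\[
\calB(e^{\tau x\cdot\theta}u,e^{-\tau x\cdot\theta}v)=\ell(v),\qquad v\in C_c^\infty(\R^n).
\]
The implicit constants do not depend on $\tau$ or $\theta$.
\end{lema}

\begin{proof}
Let $\varepsilon_\tau=\tau^s\sup_{|y|\le1/\tau}\|a(\cdot+y)-a\|_{L^p}$. This is bounded by a multiple of $\|a\|_{W^{s,p}}$, and it tends to $0$ when $a\in C_c^\infty$, because $s<1$. By density, $\varepsilon_\tau\to0$.

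Under the change of variables $x\mapsto\tau x$, the forms and the squared norm are all multiplied by the same power of $\tau$. We may therefore take $\tau=1$, replacing $a$ by $a(\cdot/\tau)$. Since $s=n/p$, the new function satisfies $|a|\le M$ and $\|a(\cdot+y)-a\|_{L^p}\le\varepsilon_\tau$ for $|y|\le1$. Consequently
\[
|b|\le2M,\qquad|A|\le C(n)M,\qquad\|b\|_{L^p}+\|A\|_{L^p}\les\varepsilon_\tau .
\]
Put $a_y=a-a(\cdot-y)$. As $\varphi$ is even, $b=\frac12\int\varphi(y)(a_y-a_y(\cdot+y))\,dy$. Hence $b=\dv F$, where
\[
F=-\frac12\int\!\!\int_0^1\varphi(y)\,y\,a_y(\cdot+ty)\,dt\,dy,\qquad\|F\|_{L^p}\les\varepsilon_\tau .
\]

Consider the sesquilinear forms $B_0(u,v)=(2\pi)^{-n}\int P\,\hat u\,\overline{\hat v}$ and
\begin{align*}
Q(u,v)&=\calQ(e^{x\cdot\theta}u,e^{-x\cdot\theta}\bar v)\\
&=\int(e^b-1)(\nabla u+\theta u)\cdot(\nabla\bar v-\theta\bar v)-e^bA\cdot\nabla(u\bar v)+e^b|A|^2u\bar v .
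\end{align*}
For $v\in C_c^\infty$, their sum is $\calB(e^{x\cdot\theta}u,e^{-x\cdot\theta}\bar v)$. Write $u=u^{lo}+u^{hi}$, where $\hat u^{lo}$ is the restriction of $\hat u$ to $\{|\xi|\le C_0\}$.

At high frequencies, $\|u^{hi}\|_{L^2}\le C_0^{-1}\|\nabla u^{hi}\|_{L^2}$, and $\|u^{hi}\|_\calX$ is within a factor $2$ of $\|\nabla u^{hi}\|_{L^2}$. So $Q(u^{hi},v^{hi})$ is a bounded form. We fix $C_0$, depending only on $n$ and $M$, so large that
\begin{equation}\label{hi}
\operatorname{Re}(B_0+Q)(u^{hi},u^{hi})\ge\int e^b|\nabla u^{hi}|^2-\frac{C(n,M)}{C_0}\|\nabla u^{hi}\|_{L^2}^2\ge c\|u^{hi}\|_\calX^2,
\end{equation}
with $c=e^{-2M}/8$.

For the other terms, let $w=b^2+|A|^2$ and
\[
\delta(\theta)=N_\theta(\dv F)+N_\theta(\dv A)+N_\theta(w)+N_\theta(w)^{1/2} .
\]
By Theorem \ref{bil}, $\int\delta\,d\theta\les\varepsilon_\tau+\varepsilon_\tau^2$. By density, the bounds defining these four quantities apply to $u^{lo},v^{lo}$. They also apply to their derivatives, since $\|\partial_ju^{lo}\|_\calX\le C_0\|u\|_\calX$. We have
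\[
e^b-1=\dv F+O(w),\qquad e^bA=A+O(w),\qquad e^b|A|^2=O(w).
\]
Using Cauchy--Schwarz for the $O(w)$ terms, we get $|Q(u^{lo},v^{lo})|\les\delta(\theta)\|u\|_\calX\|v\|_\calX$. All the coefficients of $Q$ are $O(w^{1/2})$, so
\[
|Q(u^{lo},v^{hi})|\les\Big(\int w\,(|u^{lo}|^2+|\nabla u^{lo}|^2)\Big)^{\frac12}\|v^{hi}\|_{H^1}\les\delta(\theta)\|u\|_\calX\|v\|_\calX ,
\]
and likewise for $Q(u^{hi},v^{lo})$. Let $\delta_\tau$ be a sufficiently large constant multiple of $\delta$. If $\delta_\tau(\theta)\le1$, then
\begin{equation}\label{lo}
|Q(u,v)-Q(u^{hi},v^{hi})|\le\frac c2\|u\|_\calX\|v\|_\calX ,
\end{equation}
and \eqref{Qb} follows.

Let $J$ be the Fourier multiplier equal to $P/|P|$ for $|\xi|\le C_0$ and to $1$ elsewhere. It is unitary on $\calX$, and $B_0(u,Ju)=\|u^{lo}\|_\calX^2+B_0(u^{hi},u^{hi})$. By \eqref{hi} and \eqref{lo},
\[
\operatorname{Re}(B_0+Q)(u,Ju)\ge\frac c2\|u\|_\calX^2 .
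\]
We apply the Lax--Milgram theorem to the form $(u,v)\mapsto(B_0+Q)(u,Jv)$. It gives $u\in\calX$ with $\|u\|_\calX\le2c^{-1}\|\ell\|$ and $(B_0+Q)(u,v)=\ell(\bar v)$ for all $v\in\calX$.
\end{proof}

Now let $\zeta=\tau(\theta+i\theta')$, where $\theta,\theta'$ are orthonormal. Then $\zeta\cdot\zeta=0$, so $e^{x\cdot\zeta}$ is harmonic. Define a linear functional on $\calX$ by
\[
\ell_\zeta(v)=\calQ(e^{x\cdot\zeta},e^{-\tau x\cdot\theta}v).
\]
The second lemma is a variant of the averaged estimate in \cite{HT}. It is where we need $a\in H^1$.

\begin{lema}\label{source}
The average of $\|\ell_\zeta\|^2$ over all orthonormal pairs $(\theta,\theta')$ tends to $0$ as $\tau\to\infty$.
\end{lema}

\begin{proof}
Put $h=e^{i\tau x\cdot\theta'}v$, so that $e^{-\tau x\cdot\theta}v=e^{-x\cdot\zeta}h$. By \eqref{Q} and $\zeta\cdot\zeta=0$,
\[
\ell_\zeta(v)=\int\big((e^b-1)\zeta-e^bA\big)\cdot\nabla h+e^b|A|^2h .
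\]
Also $\|v\|_\calX^2=(2\pi)^{-n}\int|p_\zeta||\hat h|^2$, where $p_\zeta(\xi)=|\xi|^2-2\tau\,\xi\cdot\theta'-2i\tau\,\xi\cdot\theta$.

We claim that for $\xi\neq0$ the average of $|p_\zeta(\xi)|^{-1}$ is $\les|\xi|^{-1}(\tau+|\xi|)^{-1}$. For $|\xi|\ge4\tau$ this holds pointwise. Otherwise write $|p_\zeta(\xi)|=2\tau|\xi|\,|z-z_0|$, with $z=|\xi|^{-1}(\xi\cdot\theta',\xi\cdot\theta)$ and $z_0=(|\xi|/(2\tau),0)$. The point $z$ is distributed on the unit disc with density $c_n(1-|z|^2)^{(n-4)/2}$. In polar coordinates, the average of $|z-z_0|^{-1}$ is therefore at most a constant times
\[
\int_0^1(1-r)^{-1/2}\log\Big(2+\frac1{|r-|z_0||}\Big)dr\les1 .
\]
This proves the claim.

By Cauchy--Schwarz and the claim, the average of $\|\ell_\zeta\|^2$ is at most a constant times
\[
\tau^2\|b\|_{L^2}^2+\int\frac{|\xi|}{\tau+|\xi|}\,\big|\widehat{e^bA}(\xi)\big|^2d\xi+\tau^{-1}\big\|e^b|A|^2\big\|_{\dot H^{-1/2}}^2 .
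\]
The first term tends to $0$ by dominated convergence, because $a\in H^1$ and $\tau|1-\hat\varphi(\xi/\tau)|\les|\xi|\min(1,|\xi|/\tau)$. The second tends to $0$ because $e^bA\to\frac12\nabla a$ in $L^2$.

For the third, use $L^{2n/(n+1)}\subset\dot H^{-1/2}$. Since $\frac{4n}{n+1}\le p$ and $A$ is supported in a fixed ball, this term is $\les\tau^{-1}\|A\|_{L^p}^4$. As $\|A\|_{L^p}\les\tau^{1-s}$, it is $\les\tau^{3-4s}$, which tends to $0$ because $s>\frac34$.
\end{proof}

We can now prove the theorem. We add a subscript $j$ to the objects built from $a_j$. Fix $k_0\in\R^n$ and orthonormal vectors $\theta_0,\theta_0'$ orthogonal to $k_0$. For $O$ in the orthogonal group and large $\tau$, put $k=Ok_0$, $\theta=O\theta_0$ and
\[
\zeta_1=\tau\theta-\frac i2k+i\sqrt{\tau^2-|k|^2/4}\;O\theta_0',\qquad\zeta_2=-\zeta_1-ik .
\]
When $O$ is distributed according to Haar measure, $\tau^{-1}(\operatorname{Re}\zeta_m,\operatorname{Im}\zeta_m)$ is a uniformly distributed orthonormal pair, for $m=1,2$. By Lemmas \ref{solve} and \ref{source}, the quantity
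\[
\sum_{j=1,2}\big(\delta_{j,\tau}(\theta)+\delta_{j,\tau}(-\theta)+\|\ell_{j,\zeta_1}\|+\|\ell_{j,\zeta_2}\|\big)
\]
tends to $0$ in $L^1(dO)$. Along a sequence $\tau\to\infty$ it tends to $0$ for almost every $O$. Fix such an $O$.

For large $\tau$ in the sequence, apply Lemma \ref{solve} to $a_1,\theta,-\ell_{1,\zeta_1}$ and to $a_2,-\theta,-\ell_{2,\zeta_2}$. We obtain $u_1,u_2$ with $\|u_j\|_\calX\to0$ such that
\[
W_1=e^{x\cdot\zeta_1}+e^{\tau x\cdot\theta}u_1,\qquad W_2=e^{x\cdot\zeta_2}+e^{-\tau x\cdot\theta}u_2
\]
satisfy $\calB_j(W_j,\cdot)=0$ on compactly supported $H^1$ functions. Thus $U_j=\sigma_j^{-1}W_j$ solves $\dv(\gamma_j\nabla U_j)=0$ in $\R^n$.

Let $D$ be an open ball containing $\overline\Omega$ and the supports of $a_j$ and $a_j^\tau$. Since $\Lambda_{\gamma_1}=\Lambda_{\gamma_2}$ and $\gamma_1=\gamma_2$ outside $\Omega$,
\begin{equation}\label{ale}
\int_D\gamma_1\nabla U_1\cdot\nabla U_2=\int_D\gamma_2\nabla U_1\cdot\nabla U_2 .
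\end{equation}
The function $U_2-\sigma_1^{-1}W_2$ has compact support in $D$. By the equation for $U_1$, we may replace $U_2$ by $\sigma_1^{-1}W_2$ on the left side of \eqref{ale}, which then equals $\int_D\nabla W_1\cdot\nabla W_2+\calQ_1(W_1,W_2)$. The right side is treated in the same way, and we conclude that
\[
\calQ_1(W_1,W_2)=\calQ_2(W_1,W_2).
\]

For $j=1,2$ we expand
\[
\calQ_j(W_1,W_2)=\calQ_j(e^{x\cdot\zeta_1},e^{x\cdot\zeta_2})+\ell_{j,\zeta_1}(u_2)+\ell_{j,\zeta_2}(u_1)+\calQ_j(e^{\tau x\cdot\theta}u_1,e^{-\tau x\cdot\theta}u_2).
\]
The last three terms tend to $0$, by \eqref{Qb} and the choice of $O$. Since $\zeta_1\cdot\zeta_2=-|k|^2/2$, the first term is
\[
\int e^{-ik\cdot x}\Big(-\frac{|k|^2}2(e^{b_j}-1)+i\,e^{b_j}A_j\cdot k+e^{b_j}|A_j|^2\Big)dx .
\]
We have $A_j\to\frac12\nabla a_j$ and $b_j\to0$ in $L^2$, with $|b_j|\les1$. So this term converges to $\hat q_j(k)$, where
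\[
q_j=\tfrac12\Delta a_j+\tfrac14|\nabla a_j|^2 .
\]
Hence $\hat q_1(Ok_0)=\hat q_2(Ok_0)$ for every $k_0$ and almost every $O$. The $q_j$ have compact support, so the $\hat q_j$ are continuous, and $q_1=q_2$.

The last step is standard. The identity $q_1=q_2$ says that
\[
\int\nabla(a_1-a_2)\cdot\Big(\nabla\phi-\tfrac12\phi\,\nabla(a_1+a_2)\Big)=0
\]
for $\phi\in C_c^\infty$. By mollification it holds for all compactly supported $\phi\in H^1\cap L^\infty$. Taking $\phi=(a_1-a_2)e^{(a_1+a_2)/2}$ gives
\[
\int e^{(a_1+a_2)/2}\,|\nabla(a_1-a_2)|^2=0 .
\]
Since $a_1-a_2$ has compact support, it vanishes. This proves Theorem \ref{main}.

It remains to deduce Corollary \ref{cor}. For i), the Sobolev embedding gives $W^{1,n}(\Omega)\subset H^1(\Omega)\cap W^{s,n/s}(\Omega)$ for every $0<s<1$. For ii), we have $C^\alpha(\overline\Omega)\subset W^{s,n/s}(\Omega)$ whenever $s_n<s<\alpha$.

\end{document}
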